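\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Infinitely Renormalisable Dissipative Maps\\ with and without Bounded Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Cantor set on which a smooth dissipative diffeomorphism of the plane acts as an adding machine has unbounded geometry whenever it carries only one critical orbit. There is no restriction on the combinatorics or on the strength of the dissipation. In the other direction, for every finite $r$ and every $b\in(0,1)$ we construct an infinitely renormalisable $C^r$ map of the disk, with constant Jacobian $b$, whose Cantor set has bounded geometry.
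\end{abstract}

\section{Introduction}
\subsection{Background}
De Carvalho, Lyubich and Martens~\cite{dCML} developed period-doubling renormalisation for H\'enon-like maps
\[F(x,y)=(f(x)-\e(x,y),x),\]
with $f$ unimodal and $\e$ small, and Hazard~\cite{Haz} treated all stationary combinatorics. An infinitely renormalisable map of this kind has an invariant Cantor set $\OO$ on which it acts as an adding machine. Its contraction of area along $\OO$ is measured by the average Jacobian $b$.

For unimodal maps of bounded type, each piece of the Cantor set is comparable in size to its subpieces and to the gaps between them. This property, bounded geometry, was shown in~\cite{dCML} to fail in dimension two for a residual set of small $b$. Hazard, Lyubich and Martens~\cite{HLM} proved that it fails for almost every small $b$, for each stationary type; see~\cite{Nam} for an extension. These proofs use a resonance between powers of $b$ and powers of the universal scaling ratio. They therefore depend on stationarity and leave out a set of values of $b$. In~\cite{HLM} it is asked whether bounded geometry ever occurs, and it is pointed out that no example was known even in the wider class of infinitely renormalisable disk maps studied in~\cite{CGM,Mor}. In those two papers a form of bounded geometry is a hypothesis.

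The theory has since left the perturbative setting. Crovisier, Lyubich, Pujals and Yang~\cite{CLPY} renormalise diffeomorphisms with a single critical orbit, and Yang~\cite{Yang} proves convergence of renormalisation for regular H\'enon-like maps of bounded type. The notion of a critical point for a surface diffeomorphism, as the obstruction to a dominated splitting, is due to Pujals and Rodriguez Hertz~\cite{PRH}; see also~\cite{CP}. We use a variant of it to study the question of~\cite{HLM} in this generality.

\subsection{Statement of Results}
Let $\OO$ be an adding machine of a planar diffeomorphism $F$, with average Jacobian $b<1$. A nonzero tangent vector $w$ at $z\in\OO$ is \emph{$\lambda$-critical}, where $b<\lambda<1$, if
\[\sup_{j\in\ZZ}\lambda^{-j}|DF^j(z)w|<\infty .\]
We then call $z$ a \emph{critical point}. We say $\OO$ is \emph{unicritical} if its critical points, for all $\lambda$ together, lie on at most one orbit.

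\begin{thm}\label{main}
Let $F$ be a $C^\infty$ embedding of an open subset of the plane, and let $\OO$ be a unicritical adding machine of $F$ with average Jacobian $b<1$. Then $\OO$ has unbounded geometry. The same holds if $F$ is $C^r$, $r\geq3$, and the tangency at the critical orbit has order less than $r$.
\end{thm}

The order of the tangency is defined in Section~\ref{tangency}. The theorem assumes nothing about the combinatorics, the size of $b$, or the form or convergence of the renormalisations.

\begin{cor}\label{henon}
The Cantor set of a $C^\infty$ infinitely regularly H\'enon-like renormalisable map, in the sense of~\cite{Yang}, of any bounded combinatorial type, has unbounded geometry. So does the Cantor set of every map considered in~\cite{HLM} with $b>0$.
\end{cor}

For unbounded type the conclusion is immediate (Lemma~\ref{metric}). One might now expect dissipation alone to rule out bounded geometry. This is false in every finite class of smoothness.

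\begin{thm}\label{example}
For every finite $r\geq1$ and every $b\in(0,1)$ there is $f\in C^r(\RR)$ such that $F(x,y)=(f(x)-by,x)$ maps a rectangle into itself, is infinitely renormalisable with eventually period-tripling combinatorics, and has a Cantor set with bounded geometry. The boxes may be taken to be parallelograms.
\end{thm}

To our knowledge these are the first dissipative examples. The function $f$ is not unimodal: two degenerate critical orbits take turns to fold the Cantor set.

The paper is arranged as follows. Section~\ref{prelim} contains definitions. In Sections~\ref{boxing}--\ref{returns} we suppose that a unicritical adding machine has bounded geometry. We show that it has a fold at a point $\tau$, and that it approaches $\tau$ from both sides at every scale. The main step is an addition formula for the directions which iterates of $DF$ at $\tau$ nearly annihilate. It shows that these directions form arbitrarily dense patterns, so some of them come close to chords of $\OO$. This replaces the resonance condition. Section~\ref{unicrit} verifies unicriticality for H\'enon-like maps, Section~\ref{construction} builds the examples, and Section~\ref{proofs} completes the proofs.

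Several ingredients have precedents. The final collapse of a chord is the horizontal overlap of~\cite{dCML,HLM}. Section~\ref{tangency} gives finite-time versions of the normal form and pinching theorems of~\cite{CLPY}. Lemma~\ref{tip} uses an idea from Sacker--Sell theory~\cite{SS}. Smooth extension of a piecewise affine model was used for interval maps in~\cite{CMMT}.

\subsection{Open Problems}
We do not know whether a dissipative $C^\infty$ or analytic map can have bounded geometry. By Theorem~\ref{main} it would need at least two critical orbits. The construction of Section~\ref{construction} does not reach $C^\infty$, since it keeps the geometry bounded by letting certain slopes decay only exponentially. We also leave open the case of a single flat critical orbit in finite smoothness, and the case $b=1$.

\section{Preliminaries}\label{prelim}
\subsection{Notations and Conventions}
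Constants $C$ may change from line to line, and $a\asymp a'$ means $C^{-1}\leq a/a'\leq C$. For a tangent vector $w$ at $z$ we write $z_j=F^jz$ and $w_j=DF^j(z)w$. When $F$ is $C^\infty$, $r$ denotes a large finite integer.

A nondecreasing sequence $\omega_k\geq1$ is \emph{tempered} if $\log\omega_k=o(k)$. We write $a_k\prec a'_k$ if $|a_k|\leq\omega_ka'_k$ for some tempered $\omega$. \emph{Tempered balls} and \emph{intervals} are those of radius $1/\omega_k$. We shrink them finitely many times without comment. By the Landau--Kolmogorov interpolation inequality, if $g_k\prec\lambda^k$ and $g_k^{(r)}\prec1$ on tempered intervals, with $\lambda<1$, then $g_k^{(i)}\prec\lambda^{k(1-i/r)}$ for $i<r$.

\subsection{Adding Machines}
An \emph{adding machine} of $F$ is a compact set $\OO$ with partitions into compact \emph{pieces} $\OO^n_j$, $j\in\ZZ/q_n$, of \emph{depth} $n\geq0$, as follows. We have $q_0=1$, each $q_n$ is a proper divisor of $q_{n+1}$,
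\[F(\OO^n_j)=\OO^n_{j+1},\qquad \OO^{n+1}_j\subset\OO^n_j,\]
and $\max_j\diam\OO^n_j\to0$. The \emph{children} of a piece are the pieces of the next depth inside it. The action is minimal and has a unique invariant probability $\mu$. The average Jacobian is $b=\exp\int\log|\det DF|\,d\mu$. Unique ergodicity gives
\begin{equation}\label{det}
|\det DF^k(z)|=b^{k+o(|k|)}\qquad\text{uniformly for }z\in\OO .
\end{equation}

\subsection{H\'enon-like Maps}\label{henonlike}
The following definition collects all that we need from renormalisation theory. It is used only for Corollary~\ref{henon}.

\begin{defn}\label{asymp}
The adding machine $\OO$ is \emph{asymptotically unimodal} if for large $n$ there are diffeomorphisms $\Psi_n$ onto neighbourhoods of $\OO^n_0$ such that $F_n=\Psi_n^{-1}F^{q_n}\Psi_n$ has the form $(\phi_n(x,y),x)$ near $\OO_n=\Psi_n^{-1}(\OO^n_0)$, and:
\begin{enumerate}
\item[(H-1)] $\log\|(D\Psi_n)^{\pm1}\|\leq o(q_n)$ uniformly on $\OO_n$.
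\item[(H-2)] Every sequence $n\to\infty$ has a subsequence along which $q_{n+l}/q_n\to Q_l<\infty$ for each $l$, and
\[\sup_{(x,y)\in\OO_n}\big(|\phi_n(x,y)-f(x)|+|\partial_x\phi_n(x,y)-f'(x)|\big)\to0 .\]
Here $f$ is a $C^1$ unimodal map of a compact interval, with one critical point, which is renormalisable with each period $Q_l$.
\end{enumerate}
\end{defn}

For the maps of~\cite{HLM}, the renormalisations $F_n$ converge as holomorphic maps to $(f_*(x),x)$, where $f_*$ is the unimodal fixed point. Moreover $\Psi_n$ is a composition of $n$ scope maps, which converge to a diffeomorphism; see~\cite{Haz} and~\cite[Section 2]{HLM}. So (H-1) and (H-2) hold. For smooth regularly H\'enon-like renormalisable maps of bounded type they are supplied by the convergence theorem~\cite[Theorem A]{Yang}. In that setting the rescaled charts change lengths by factors at most exponential in $n$, the dependence of $\phi_n$ on $y$ tends to zero, and $\phi_n(\cdot,0)$ approaches the unimodal renormalisation attractor with the same combinatorics.

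\section{Boxings and Bounded Geometry}\label{boxing}
\subsection{Boxings}
As in~\cite{HLM}, a \emph{boxing} is a family of simply connected open sets $B^n_j\supset\OO^n_j$, pairwise disjoint for each $n$, with $B^{n+1}_j\subset B^n_j$ and $F(B^n_j)\subset B^n_{j+1}$. It has \emph{bounded geometry} if, for any box $B$ and distinct children $B',B''$,
\begin{align}
\diam B'&\asymp\dist(B',B''),\label{bg1}\\
C^{-1}\diam B<\diam B'&<(1-C^{-1})\diam B.\label{bg2}
\end{align}
The set $\OO$ has bounded geometry if some boxing does, and \emph{unbounded geometry} otherwise.

Let $P,P',P''$ be the pieces of $\OO$ in $B,B',B''$. Under (\ref{bg1}) and (\ref{bg2}),
\[\diam P\leq\diam B\leq C\dist(B',B'')\leq C\dist(P',P'')\leq C\diam P .\]
So each piece is comparable to its box, and
\begin{equation}\label{bg}
\diam P\leq C\diam P',\qquad \diam P\leq C\dist(P',P'').
\end{equation}
We shall disprove (\ref{bg}), which does not refer to boxes. (For the parameters it treats, \cite{HLM} shows that (\ref{bg1}) fails on its own. We do not claim this.)

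\medskip\noindent\textbf{Standing assumption.} \emph{Until the end of Section~\ref{returns}, $F$ and $\OO$ are as in Theorem~\ref{main} and (\ref{bg}) holds.}

\subsection{Consequences of Bounded Geometry}
\begin{lem}\label{metric}
Condition (\ref{bg}) implies that $q_{n+1}/q_n$ is bounded, and that there are $\alpha>0$ and $0<\theta_1<\theta_2<1$ with the following properties, for all $z,z',z''\in\OO$ and $j\in\ZZ$.
\begin{enumerate}
\item If $P'\subset P$ are pieces whose depths differ by $l$, then $\theta_1^l\leq\diam P'/\diam P\leq C\theta_2^l$.
\item $|z'_j-z_j|\leq C|z'-z|^\alpha$.
\item $|z_m-z|\geq C^{-1}m^{-1/\alpha}$ for $m\geq1$, and $\{z_m:1\leq m\leq C\rho^{-1/\alpha}\}$ is $\rho$-dense in $\OO$ for $0<\rho<1$.
\item For each $A$ there is $A'$ such that $|z'-z|\leq A|z''-z|$ implies $|z'_j-z_j|\leq A'|z''_j-z_j|$.
\end{enumerate}
\end{lem}
\begin{proof}
A planar set of diameter $d$ contains boundedly many $(d/2C)$-separated points. This bounds the number of children. It also bounds $l$ when $\diam P'\geq\frac12\diam P$: in each of the $l$ pieces $P''$ with $P'\subsetneq P''\subset P$, choose a point in a child not containing $P'$. This gives (i).

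By (\ref{bg}), $|z'-z|$ is comparable to the diameter of the smallest piece containing $z$ and $z'$. The depth of that piece is unchanged by $F$, and for $z'=z_m$ it is the largest $n$ with $q_n\mid m$. Since $2^n\leq q_n\leq C^n$, (ii) and (iii) follow from (i). In (iv), the smallest piece containing $z,z'$ is at most a bounded number of levels above the one containing $z,z''$, and this persists under iteration.
\end{proof}

\begin{lem}\label{tempered}
The Lyapunov exponents of $\mu$ are $0$ and $\log b$. Uniformly for $z\in\OO$, $k\geq0$ and $z'$ in a tempered ball about $z$, the derivatives of $F^k$ at $z'$ of orders $1,\dots,r$ are $\prec1$, and
\[\det DF^k(z')/\det DF^k(z)-1\prec|z'-z| .\]
\end{lem}
\begin{proof}
Suppose neither exponent is zero. Pesin charts~\cite{KM} then give $\chi>0$ such that, for every $\eta>0$, almost every $z$ and all large $k$,
\[\max_{|j|\leq k}|z'_j-z_j|\leq e^{-\eta k}\quad\Longrightarrow\quad|z'-z|\leq e^{-\chi k}.\]
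Take $\eta<\alpha\chi$, take $z'\in\OO\setminus\{z\}$ close to $z$, and let $k$ be the largest integer with $C|z'-z|^\alpha\leq e^{-\eta k}$. Lemma~\ref{metric}(ii) gives a contradiction. The exponents have sum $\log b$, so they are as stated.

For a uniquely ergodic system, $\frac1k\sup_\OO\log\|DF^k\|$ tends to the top exponent~\cite{Fur}. So given $\eta>0$ there is $N$ with $\|DF^N\|\leq e^{\eta N}$ on a neighbourhood of $\OO$. A ball of radius $C^{-1}e^{-\eta k}$ about $z$ stays in this neighbourhood for $k$ iterates, and along its orbit $\|DF^j\|\leq Ce^{\eta j}$. The chain rule bounds the derivatives of $F^k$ of order at most $r$ by $Ce^{2r\eta k}$. Also $\log|\det DF^k|$ is a sum of $k$ functions with Lipschitz constants at most $Ce^{\eta k}$. A diagonal argument in $\eta$ completes the proof.
\end{proof}

\section{The Critical Orbit}\label{critical}
\subsection{Reversal of Order}
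Fix $z\in\OO$. For a given depth $n$ put $q=q_n$. Let $\Delta_j$ be the triangle with vertices $z_j,z_{j+q},z_{j+2q}$, labelled $0,1,2$, and let $d_j$ be the diameter of the piece of depth $n$ containing it. The vertices lie in distinct pieces of depth $n+2$, so all sides of $\Delta_j$ are $\asymp d_j$.

Call $j$ a \emph{record} if $d_{j+i}\leq b^{i/3}d_j$ for all $i\leq0$. As $d_j$ is $q$-periodic, records exist and form a $q$-periodic set. At records, the largest angle of $\Delta_j$ tends to $\pi$ uniformly as $n\to\infty$. Otherwise the normalised sides would accumulate on two independent vectors, both with $|w_{-k}|\leq Cb^{-k/3}$ for $k\geq0$, against (\ref{det}). So at each record $\Delta_j$ has a \emph{middle vertex}.

\begin{lem}\label{reversal}
For every large $n$ there are consecutive records $j<j'$ whose middle vertices have different labels. They satisfy $j'-j\to\infty$ as $n\to\infty$, and
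\begin{equation}\label{record}
d_{j+i}\leq b^{i/3}d_j\quad(i<j'-j),\qquad d_{j'}\geq b^{(j'-j)/3}d_j .
\end{equation}
In particular, every limit of normalised sides of $\Delta_j$ is $b^{1/3}$-critical.
\end{lem}
\begin{proof}
Suppose that, for arbitrarily large $n$, the label is the same at all records. Take a record $j$. For fixed $N$ the points $z_{j+iq}$, $0\leq i\leq N$, lie within $o(d_j)$ of a line. Their positions $t_i$ along it, in units of $d_j$, lie in a bounded interval, and $|t_{i+1}-t_i|$ and $|t_{i+2}-t_i|$ are at least $C^{-1}$. If the label is $1$, then $t_i$ is monotone. If it is $0$ or $2$, then $|t_{i+1}-t_i|$ respectively increases or decreases by at least $C^{-1}$ at every step. Each case is impossible for large $N$.

A fixed iterate of $F$ is asymptotically affine on small triangles, so it preserves the middle vertex. Hence $j'-j\to\infty$. Finally, (\ref{record}) says that $j$ and $j'$ are consecutive records.
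\end{proof}

\subsection{The Tip}
Thus there is exactly one critical orbit. Fix a point $\tau$ on it, which we call the \emph{tip}. For a vector $w$ put $h_\lambda(j)=\log|w_j|-j\log\lambda$. This function has bounded increments. Call $j$ an \emph{$L$-peak} if $h_\lambda(i)\leq h_\lambda(j)$ whenever $|i-j|\leq L$. As $L\to\infty$, the unit vectors at $L$-peaks accumulate only on $\lambda$-critical vectors.

\begin{lem}\label{tip}
There is a unit vector $v$ at $\tau$ which is $\lambda$-critical for every $\lambda\in(b,1)$.
\end{lem}
\begin{proof}
Let $w$ be $\lambda_0$-critical, and let $Y$ be the closure of its orbit in the unit tangent bundle. Each ergodic measure on $Y$ has exponent $0$ or $\log b$. They cannot all have exponent $\log b$, since then $|w_{-k}|=b^{-k+o(k)}$. Nor can they all have exponent $0$, since then $|w_k|=e^{o(k)}$. So the orbit of $w$ contains arbitrarily long segments with growth rate near $0$, and others with rate near $\log b$. Hence for each $\lambda\in(b,1)$ the function $h_\lambda$ has arbitrarily large rises and falls.

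If $\lambda>\lambda_0$ then $h_\lambda(j)\to-\infty$ as $j\to+\infty$. Maximising $h_\lambda$ over $[j,\infty)$, where $j$ begins a large rise, gives an $L$-peak with $L$ large. If $\lambda<\lambda_0$ then $h_\lambda(j)\to-\infty$ as $j\to-\infty$, and we maximise over $(-\infty,j]$, where $j$ ends a large fall. So $\lambda$-critical vectors exist for every $\lambda$, and by unicriticality we may take them at $\tau$.

If a $\lambda$-critical and a $\lambda'$-critical vector at $\tau$ are independent, then $|\det DF^j(\tau)|\leq C(\lambda\lambda')^j$ for all $j\in\ZZ$, so $\lambda\lambda'=b$. Comparing any two with a third, for a value other than $b/\lambda$ and $b/\lambda'$, shows that they are all parallel.
\end{proof}

Choose orthonormal coordinates $(x,y)$ centred at $\tau$ with $v=\partial_y$, and put $u=\partial_x$. Lemmas~\ref{tempered} and~\ref{tip}, with (\ref{det}), give
\begin{equation}\label{growth}
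|v_k|=b^{k+o(k)},\qquad|v_{-k}|=e^{o(k)},\qquad|u_k|=e^{o(k)}\qquad(k\to+\infty).
\end{equation}

\subsection{The Tangency}\label{tangency}
We now construct approximate strong stable and centre curves through $\tau$.

\begin{lem}\label{curves}
There are functions $s_k,c_k$ on tempered intervals about $0$, vanishing at $0$ with their first derivatives, and with $C^r$ norms $\prec1$, such that:
\begin{enumerate}
\item For $\Gamma_k(y)=(s_k(y),y)$ we have $(F^k\circ\Gamma_k)'(y)=t_k(y)v_k$, where $t_k(y)-1\prec|y|$.
\item On a tempered ball about $\tau_{-k}$, the function $(x-c_k(y))\circ F^k$ is $\prec b^k$ and its derivative is $\prec b^{2k/3}$.
\item $s'_{k+1}-s'_k\prec b^{4k/3}$, and the Taylor coefficients of $s_k$ and $c_k$ at $0$ of degree less than $r$ converge exponentially fast.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\pi_k$ be the linear form with $\pi_k(u_k)=1$ and $\pi_k(v_k)=0$. Its norm is $|v_k|/|\det DF^k(\tau)|\prec1$. So $H_k(z)=\pi_k(F^kz-\tau_k)$ has $C^r$ norm $\prec1$ on a tempered ball, and $DH_k(\tau)=dx$. On a smaller tempered ball $\partial_xH_k\geq\frac12$, and the zero set of $H_k$ is a graph $x=s_k(y)$. The curve $F^k\circ\Gamma_k$ lies in the line $\tau_k+\RR v_k$. Taking the determinant of its velocity with $DF^k(\Gamma_k)u$ gives
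\[t_k=\frac{\det DF^k(\Gamma_k)}{\det DF^k(\tau)\,\partial_xH_k(\Gamma_k)},\]
which proves (i). Thus $F^k\Gamma_k(y)=\tau_k+O(1)v_k$. Applying $F$ once more gives $H_{k+1}\circ\Gamma_k\prec|v_k|^2$, so $s_{k+1}-s_k\prec b^{2k}$.

Next let $\nu$ be a unit vector normal to $v_{-k}$, and put $\Phi(t,t')=F^k(\tau_{-k}+tv_{-k}+t'\nu)$. This map has $C^r$ norm $\prec1$ and Jacobian $\prec b^k$ on a tempered ball, and $\partial_t\Phi(0,0)=v$. So $(y\circ\Phi,t')$ are coordinates on a tempered ball, and in them $\Phi=(g(y,t'),y)$. The function $g$ has $C^r$ norm $\prec1$, and the bound on the Jacobian says that $\partial_{t'}g\prec b^k$. Put $c_k(y)=g(y,0)$. Then (ii) follows by interpolation in $y$. The graph of $c_{k+1}$ over a small tempered interval lies in the $F^k$-image of the ball in (ii), so $c_{k+1}-c_k\prec b^k$. Interpolation now gives (iii).
\end{proof}

The \emph{order} $\ell\geq2$ of the tangency is the lowest degree in which the limiting Taylor coefficients of $s_k$ and $c_k$ differ. The case $\ell=2$ is a quadratic tangency. For small $\rho>0$ put
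\[K=K(\rho)=\lceil\Lambda\log(1/\rho)\rceil .\]
Everything below holds for each sufficiently large constant $\Lambda$, and $o(\cdot)$ refers to $\rho\to0$. Tempered quantities at times $k\leq K$ are at most $\rho^{-o(1)}$, while quantities exponentially small in $K$ are $O(\rho^{r+1})$. If $z\in\OO$ and $|z-\tau|\leq\rho$, then $|z_{-K}-\tau_{-K}|\leq C\rho^\alpha$ by Lemma~\ref{metric}(ii). So Lemma~\ref{curves}(ii) applies at $z_{-K}$.

\begin{lem}
If $F$ is $C^\infty$, then $\ell<r$ once $r>1/\alpha$.
\end{lem}
\begin{proof}
Suppose the limiting coefficients agree in all degrees less than $r$. Let $z\in\OO$ with $\rho=|z-\tau|>0$ small. Then $z$ is within $O(\rho^r)$ of the graph of $c_K$, hence within $\rho^{r-o(1)}$ of the graph of $s_K$. By Lemma~\ref{curves}(i), $|z_K-\tau_K|\leq\rho^{r-o(1)}$. Lemma~\ref{metric}(ii) then gives $\rho\leq\rho^{\alpha r-o(1)}$, which is false.
\end{proof}

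So $\ell<r$ in both cases of Theorem~\ref{main}. Let $s(y)$ be the limit of the Taylor polynomials of $s_k$ of degree $\ell$. The corresponding limit for $c_k$ is $s(y)+\kappa y^\ell$, with $\kappa\neq0$. For $|y|\leq\rho$, Taylor's theorem gives
\begin{equation}\label{taylor}
|s_K'-s'|+|c_K'-s'-\kappa\ell y^{\ell-1}|\leq\rho^{\ell-o(1)} .
\end{equation}

We use the coordinates $X=x-s(y)$ and $y$ near $\tau$. Let $w$ be either a tangent vector at a point $z$, or the chord $z'-z$ between two points. We denote its components in these coordinates by $w^X,w^y$. For a chord, these are the differences of the coordinates of the endpoints, and $w_k$ means $z'_k-z_k$.

\begin{lem}\label{local}
Let $z,z'\in\OO$ be within $\rho$ of $\tau$, with $y$-coordinates $y,y'$. Let $w$ be a tangent vector at $z$, or the chord $z'-z$.
\begin{enumerate}
\item $X(z)=\kappa y^\ell+o(\rho^\ell)$.
\item If $|w_{-K}|\leq b^{-K/2}|w|$, then $w^X=(\kappa D+o(\rho^{\ell-1}))w^y$. Here $D=\ell y^{\ell-1}$ for a tangent vector, and $D=(y'^\ell-y^\ell)/(y'-y)$ for a chord.
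\item Uniformly for $0\leq k\leq K$,
\begin{equation}\label{star}
w_k=w^Xu_k+w^yv_k+o\Big(\big(|w^X|+\rho^{\ell-1}|w^y|\big)|u_k|+|w^y||v_k|\Big).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{curves}(ii), the function $x-c_K(y)$ is $O(\rho^{r+1})$ at $z$. Under the hypothesis of (ii), its increment along $w$ is $\prec b^{K/6}|w|$, hence $O(\rho^{r+1})|w|$. With (\ref{taylor}) this proves (i) and (ii).

For (iii), regard $F^k$ as a function of $(X,y)$ on the rectangle $|y|\leq\rho$, $|X|\leq C\rho^\ell$, which contains $z$ and $z'$. It suffices to show that there
\[\partial_XF^k=u_k+o(|u_k|),\qquad\partial_yF^k=v_k+o(|v_k|+\rho^{\ell-1}|u_k|).\]
The first estimate holds because the error is at most $\rho^{1-o(1)}$, while $|u_k|=\rho^{o(1)}$. For bounded $k$ the second holds by continuity, so let $k\to\infty$. Summing Lemma~\ref{curves}(iii) from $k$ to $K$ and using (\ref{taylor}), we get $|s_k'-s'|\leq E$ on $|y|\leq\rho$, where $E=\omega_kb^{4k/3}+\rho^{\ell-o(1)}$. So $(X,y)$ is within $O(E)$ of $\Gamma_k(y)$, and
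\[\partial_yF^k(X,y)-(F^k\circ\Gamma_k)'(y)\prec E .\]
By (\ref{growth}) this difference is $o(|v_k|+\rho^{\ell-1}|u_k|)$. Lemma~\ref{curves}(i) finishes the proof.
\end{proof}

In particular $|y(z)|/|z-\tau|\to1$ as $z\to\tau$ in $\OO$. Since $|u_K|=\rho^{o(1)}$ and $|v_K|=O(\rho^{r+1})$, (\ref{star}) also gives
\begin{equation}\label{vertical}
|w_K|\leq b^{K/4}|w|\quad\Longrightarrow\quad w^X=o(\rho^{\ell-1})\,w^y .
\end{equation}

\section{The Cantor Set Straddles the Tip}\label{straddle}
Lemma~\ref{reversal} says that order is reversed at every depth. We show that this happens across $\tau$.

\begin{prop}\label{twosided}
There is $G\geq1$ such that, for every small real $t\neq0$ of either sign, some $z\in\OO$ satisfies
\[|z-\tau|^{\ell-1}\asymp|t|,\qquad 1\leq\kappa\,y(z)^{\ell-1}/t\leq G .\]
\end{prop}
\begin{proof}
Let $\rho_n$ be the diameter of the piece of depth $n$ containing $\tau$, so $\rho_{n+1}\asymp\rho_n$. It suffices to show that $\ell$ is even, and that for large $n$ there are $z^\pm\in\OO$ with $|z^\pm-\tau|\asymp\pm y(z^\pm)\asymp\rho_n$. For this it is enough that every sequence $n\to\infty$ has a subsequence along which such points exist, with constants depending on the subsequence.

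Take $j<j'$ from Lemma~\ref{reversal}. Along a subsequence, $\Delta_j$ converges to a critical point $\tau_a$. Put $\Delta=\Delta_{j-a}$ and $k=j'-j+a$, so $k\to\infty$. The triangles $\Delta$ and $F^k\Delta$ are asymptotically flat, with different middle vertices. By (\ref{record}) each side $w$ of $\Delta$ satisfies
\begin{equation}\label{sides}
|w_i|\leq Cb^{i/3}|w|\quad(i<k),\qquad|w_k|\geq C^{-1}b^{k/3}|w| .
\end{equation}
Let $\rho$ be the largest distance from $\tau$ to a vertex of $\Delta$. We may assume that the $y$-coordinates of the vertices, divided by $\rho$, converge to $t_0,t_1,t_2$, with $\max|t_i|=1$. Lemma~\ref{local}(ii) applies to the sides. They are therefore nearly vertical, and as they are comparable, the $t_i$ are either all equal or all distinct.

Suppose that $\ell$ is odd, or that the $t_i$ do not include both a positive and a negative number. Then the difference quotients of $t\mapsto t^\ell$ between the $t_i$ (the derivative, if they are equal) are nonzero and of one sign. By Lemma~\ref{local}(ii), the three ratios $w^X/w^y$ have one sign and modulus $\asymp\rho^{\ell-1}$. So the middle vertex of $\Delta$ is also the middle one for the coordinate $X$. By (\ref{vertical}) and (\ref{sides}) we have $k\leq K$. Then (\ref{star}) and (\ref{sides}) give
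\[b^{k/3}\leq C(\rho^{\ell-1}|u_k|+|v_k|).\]
Since $|v_k|=o(b^{k/3})$, it follows that $|v_k|=o(\rho^{\ell-1}|u_k|)$. Hence $w_k=w^X(u_k+o(|u_k|))$ for each side, and $F^k$ preserves the middle vertex. This is a contradiction.

So $\ell$ is even and the $t_i$ take both signs. The piece of depth $n$ containing $\Delta$ then has diameter $\asymp\rho$ and lies within $\rho$ of $\tau$. The smallest piece containing both it and $\tau$ has diameter $O(\rho)$, so its depth is $n-O(1)$. Thus $\rho\asymp\rho_n$, and two vertices of $\Delta$ serve as $z^\pm$.
\end{proof}

\section{Close Returns Produce Dense Patterns}\label{returns}
Identify $\RR^2$ with $\CC$ and put
\[Z_k=u_k/v_k,\qquad\text{so that}\qquad|Z_k|=b^{-k+o(k)} .\]
The vector $tu+v$ is sent by $DF^k(\tau)$ to $v_k(1+tZ_k)$. Thus, when $Z_k$ is nearly real, the direction with $t=-1/\operatorname{Re}Z_k$ is nearly annihilated. We study how a close return of $\tau$ acts on the numbers $Z_k$. First we need polynomial control along the orbit of $\tau$.

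\begin{lem}\label{poly}
There is $C_0$ such that, for all large $m$ and $0\leq k\leq m$,
\[|u_{m-k}|\leq m^{C_0}b^{-k/3}|u_m|,\qquad|v_{m+k}|\leq m^{C_0}b^{k/3}|v_m| .\]
\end{lem}
\begin{proof}
Let $h=h_{b^{1/3}}$, for either $u$ or $v$. We claim that an $L$-peak at a large time $j$ has $L\leq C\log j$. Otherwise there are $L$-peaks with $j\to\infty$ and $L/\log j\to\infty$. Along a subsequence $\tau_j$ converges to a critical point $\tau_a$. Put $\rho=|\tau_{j-a}-\tau|$. By Lemma~\ref{metric}(iii), $K(\rho)=O(\log j)=o(L)$. So the vector $w$ at time $j-a$ satisfies $|w_{\pm K}|\leq Cb^{\pm K/3}|w|$. Lemma~\ref{local}(ii) gives $|w^X|\asymp\rho^{\ell-1}|w^y|$, which contradicts (\ref{vertical}).

Put $\beta=-\log b$. For $u$ we have $h(j)=\beta j/3+o(j)$. The maximum of $h$ on $[0,m]$ is therefore attained at some $j\geq m/2$, and $j$ is an $(m-j)$-peak. So $m-j\leq C\log m$, and the maximum is at most $h(m)+C\log m$. This is the first inequality. For $v$ we have $h(j)=-2\beta j/3+o(j)$. The maximum on $[m,\infty)$ is attained at some $j\leq2m$, which is a $(j-m)$-peak, and we conclude in the same way.
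\end{proof}

\begin{prop}[Addition Formula]\label{addition}
Let $z\in\OO\setminus\{\tau\}$ tend to $\tau$, and put $\theta=\kappa\ell\,y(z)^{\ell-1}$. There are integers $m\to\infty$ and real numbers $S$ with $|S|\to\infty$, depending on $z$, such that for each fixed $A$
\[Z_{m+k}=S\,(1+\theta Z_k+o(1))\]
uniformly over those $k\geq0$ with $|\theta Z_k|\leq A$.
\end{prop}
\begin{proof}
Put $\rho=2|z-\tau|$, so $|\theta|\asymp\rho^{\ell-1}$. By Lemma~\ref{metric}(iii) there is $1\leq m\leq C\rho^{-2/\alpha}$ with $|\tau_m-z|\leq\rho^2$, and necessarily $m\geq C^{-1}\rho^{-\alpha}$. Choose $\Lambda$ so large that $m^{C_0}\leq b^{-K/12}$. As $K\leq m$, Lemma~\ref{poly} gives
\[|u_{m-K}|\leq b^{-K/2}|u_m|,\qquad|v_{m+K}|\leq b^{K/4}|v_m| .\]
By Lemma~\ref{local}(ii) and (\ref{vertical}), in the coordinates $(X,y)$ at $\tau_m$,
\[u_m=a\,(\theta+o(\theta),1),\qquad v_m=a'\,(o(\theta),1),\]
where $a,a'$ are real and nonzero. If $|\theta Z_k|\leq A$ then $k\leq K$, and (\ref{star}) yields
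\[u_{m+k}=a\,v_k(1+\theta Z_k+o(1)),\qquad v_{m+k}=a'\,v_k(1+o(1)).\]
Divide and put $S=a/a'$. The case $k=0$ shows that $|S|\sim|Z_m|\to\infty$.
\end{proof}

Say that real numbers $0<p_1<\dots<p_N$ form a \emph{pattern} if there are real numbers $T_n$ with $|T_n|\to\infty$, and times $k_i(n)\geq0$, such that $Z_{k_i(n)}/T_n\to p_i$ for every $i$. Put $p_0=0$.

\begin{cor}\label{patterns}
For every $N$ there is a pattern with $1\leq p_{i+1}-p_i\leq G$ for $0\leq i<N$.
\end{cor}
\begin{proof}
For $N=0$ take any $T_n\to\infty$. Suppose such a pattern of length $N$ is given. By Proposition~\ref{twosided}, whatever the sign of $T_n$, there are points of $\OO$ tending to $\tau$ whose slopes $\theta_n=\kappa\ell y^{\ell-1}$ satisfy $\theta_nT_n\in[1/G,1]$. Along a subsequence $\theta_nT_n\to1/p$ with $p\in[1,G]$. Apply Proposition~\ref{addition} with $k=0$ and with $k=k_i(n)$, and put $T'_n=S_n/p$. Then
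\[Z_{m}/T_n'\to p,\qquad Z_{m+k_i(n)}/T_n'\to p+p_i .\]
So $p,p+p_1,\dots,p+p_N$ is a pattern of the required kind.
\end{proof}

\section{A Condition for Unicriticality}\label{unicrit}
The standing assumption is not used in this section or the next.

\begin{prop}\label{asympuni}
An asymptotically unimodal adding machine with $b<1$ is unicritical.
\end{prop}
\begin{proof}
Let $w$ be $\lambda$-critical at $z$. Put $q=q_n$ and choose $0\leq j<q$ with $z_j\in\OO_0^n$. In the chart $\Psi_n$ the vector $w_{j+iq}$ has the form $(\delta_i,\delta_{i-1})$, where
\[\delta_{i+1}=\partial_x\phi_n\,\delta_i+\partial_y\phi_n\,\delta_{i-1},\]
the derivatives being taken at $\Psi_n^{-1}(z_{j+iq})$. By (H-1) and (\ref{det}), $|\partial_y\phi_n|=b^{q+o(q)}$. Put $\eta_i=\lambda^{-iq}|\delta_i|$. Then $\eta_i\leq e^{o(q)}$ uniformly in $i$, and $\max(\eta_0,\eta_{-1})\geq e^{-Cq}$. Since $b<\lambda<1$, there is $\gamma>0$ such that for large $n$
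\[|\partial_x\phi_n|\,\eta_i\leq e^{-2\gamma q}\max(\eta_{i-1},\eta_{i+1}).\]
If $|\partial_x\phi_n|\geq e^{-\gamma q}$ at the index $i$, we can move to a neighbouring index and multiply $\eta$ by at least $e^{\gamma q}$. This is possible only a bounded number of times. So there is a time $j_n$, with $|j_n|\leq Cq_n$, at which $z_{j_n}\in\OO^n_0$ and $|\partial_x\phi_n|<e^{-\gamma q_n}$.

We claim that, for each $l$ and all large $n$, the points of $\OO^n_0$ at which $|\partial_x\phi_n|<e^{-\gamma q_n}$ lie in a single piece of depth $n+l$. It is enough to check this along a subsequence as in (H-2). The $x$-coordinates of these points tend to the critical point $c$ of $f$. As $f$ is infinitely renormalisable, its dynamical intervals of period $Q_l$ have disjoint open neighbourhoods $V_i$, $i\in\ZZ/Q_l$, with $c\in V_0$ and $f(\overline{V_i})\subset V_{i+1}$. For large $n$, the map $F_n$ sends $\OO_n\cap\{x\in V_i\}$ into $\OO_n\cap\{x\in V_{i+1}\}$. If these sets are nonempty, minimality shows that they partition $\OO_n$. A minimal system has only one cyclic open partition of a given period, so they are the pieces of depth $n+l$. This proves the claim.

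Now let $z,z'$ be critical points, with times $j_n,j_n'$, and put $a_n=j_n-j_n'$. Then $|a_n|\leq Cq_n$, with $C$ independent of $l$, and $z_{a_n}$ and $z'$ lie in one piece of depth $n+l$ for large $n$. Hence $a_{n+1}\equiv a_n\pmod{q_{n+l}}$. If $2^{l-1}>2C$ then $|a_{n+1}-a_n|<q_{n+l}$. So $a_n$ is eventually a constant $a$, and $z'=z_a$.
\end{proof}

\section{Construction of the Examples}\label{construction}
Orbits of $F(x,y)=(f(x)-by,x)$ correspond to solutions of
\begin{equation}\label{orbit}
x_{t+1}+bx_{t-1}=f(x_t).
\end{equation}
We make $f$ locally affine on the Cantor set except at two places. Eliminating the affine steps then gives a tower of recurrences of the same form. At each level one of the two places exchanges pieces, while the other becomes flatter. The exchanging one can therefore be held at a scale where no overlap occurs.

\subsection{A Tower of Recurrences}
Fix $\sigma=1/100$, $\Theta=\min(\sigma^{9r},1-b)$, and an integer $T\geq2$ with $b^T\leq\Theta^5$. There are two \emph{types} $i\in\ZZ/2$, and we write $i'=i+1$. The recurrence of \emph{level} $n\geq0$ is
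\begin{equation}\tag{$E_n$}
\xi_++\e_n^i\,\xi_-=g_n^i(\xi).
\end{equation}
Here $\xi_-,\xi,\xi_+\in[-\sigma^n,\sigma^n]$ are the values at three consecutive \emph{sites}. Types alternate along the sites, and $i$ is the type of the middle one. A \emph{passage} of type $i$ goes from a site of type $i$ to the next site.

The parameters are numbers $m_n^i\in[\Theta^3,1]$ and, for each $n$, a choice of one type as \emph{exchanging} and the other as \emph{monotone}. They are fixed in Section~\ref{choice}. Put $A_0^i=A_0=(1-b)/(1-b^T)$, $\e_0^i=b^T$, and
\[A_{n+1}^i=m_n^iA_n^i,\qquad\e_{n+1}^i=\frac{m_n^{i'}}{m_n^i}(\e_n^i)^2\e_n^{i'} .\]
By induction,
\begin{equation}\label{eps}
0<\e_n^i\leq\Theta^{3^{n+1}+2}.
\end{equation}

Fix $n$ and omit it from $m$ and $\e$. Index the sites of level $n$ by $s\in\ZZ/6$, with even $s$ of monotone type. Give them the centres $p_s\sigma^n$, where
\[(p_0,\dots,p_5)=\tfrac13(0,1,-1,0,1,2).\]
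The sites $s=0,3$ will be the sites of level $n+1$. For $s=1,4$, with $i$ the type of $s-1$, put $\mu_s=1/m^i+\e^i$, and let $J_s$ be the interval of radius $2m^i\sigma^{n+1}$ about $p_s\sigma^n$. For $s=2,5$ put $\mu_s=1$ and use the radius $2\sigma^{n+1}$. For $s$ of type $i$ define affine functions
\begin{align*}
l_s(\xi)&=(p_{s+1}+\e^ip_{s-1})\sigma^n+\mu_s(\xi-p_s\sigma^n)&&(s\neq0,3),\\
a_n^i(\xi)&=(p_{s+1}+\e^ip_{s-1})\sigma^n+(m^i\e^{i'}+\e^i+m^{i'}\e^i\e^{i'})\xi&&(s=0,3).
\end{align*}
Let $\chi_s$ be a rescaling of a fixed smooth bump function with values in $[0,1]$, equal to $1$ on $J_s$ and supported in the concentric interval $\frac32J_s$. Set
\[L_n^i=\sum_{k\geq n}\frac{A_k^i}{A_n^i}a_k^i,\qquad
h_n^i=\sum_{\substack{s\neq0,3\\ \text{of type }i}}\chi_s\,(l_s-L_n^i),\qquad
g_n^i=L_n^i+\sum_{k\geq n}\frac{A_k^i}{A_n^i}h_k^i .\]

\begin{lem}\label{gn}
We have $g_n^i=l_s$ on $J_s$ for $s\neq0,3$ of type $i$, and $g_n^i=a_n^i+m_n^ig_{n+1}^i$ on $[-\sigma^{n+1},\sigma^{n+1}]$. Also $|g_n^i|\leq\frac34\sigma^n$ on $[-\sigma^n,\sigma^n]$. If $A_n^i\leq C\sigma^{rn}$ for all $n$, then $g_0^i$ is $C^r$.
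\end{lem}
\begin{proof}
The bumps in $h_n^i$ have disjoint supports in $\frac14\sigma^n<|\xi|<\frac34\sigma^n$, which gives the two identities. Since $p_1=p_4=\frac13$, (\ref{eps}) gives $|L_n^i|\leq\frac12\sigma^n$ on $[-\sigma^n,\sigma^n]$. On $\frac32J_s$ we have $|l_s|\leq\frac34\sigma^n$, and $g_n^i$ is a convex combination of $l_s$ and $L_n^i$. Elsewhere $|g_n^i-L_n^i|\leq2\sigma^{n+1}$. Finally $\|h_n^i\|_{C^r}\leq C\sigma^{(1-r)n}$, so the series for $g_0^i$ converges in $C^r$.
\end{proof}

Consider a passage of level $n+1$ and type $i$. It consists of three passages of level $n$, starting at $s=0$ or $s=3$. Write the values at its four sites as $p_{s+k}\sigma^n+y_k$, $0\leq k\leq3$. Given the end values $y_0,y_3\in[-\sigma^{n+1},\sigma^{n+1}]$, \emph{fill it in} by
\begin{equation}\label{fill}
y_1=m^i\e^{i'}y_0+m^iy_3,\qquad y_2=m^i\e^i\e^{i'}y_0+(1+m^i\e^i)y_3 .
\end{equation}
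The two inner values lie in $J_{s+1}$ and $J_{s+2}$. There $(E_n)$ reads
\[y_2+\e^{i'}y_0=(1/m^i+\e^i)y_1,\qquad y_3+\e^iy_1=y_2,\]
and (\ref{fill}) solves these equations. Now fill in two consecutive passages, with end values $\xi_-,\xi,\xi_+$, meeting at a site of type $i$. At that site $(E_n)$ becomes
\[m^i\xi_++m^{i'}(\e^i)^2\e^{i'}\xi_-=g_n^i(\xi)-a_n^i(\xi),\]
which is $(E_{n+1})$. So filling in turns solutions of $(E_{n+1})$ into solutions of $(E_n)$.

It remains to connect $(E_0)$ with (\ref{orbit}). Put $P_t=10t$ for $0\leq t<2T$, with indices taken modulo $2T$, and $\gamma_t=(1-b^t)/(1-b^T)$ for $0\leq t\leq T$. For $|\xi|\leq1$ define
\[f(P_t+\xi)=P_{t+1}+bP_{t-1}+\begin{cases}(1+b)\xi,&t\neq0,T,\\(1-\gamma_1+b\gamma_{T-1})\xi+A_0g_0^i(\xi),&t=iT.\end{cases}\]
Extend $f$ to $\RR$ with compact support and with the smoothness of the $g_0^i$. Fill in a passage of level $0$ and type $i$, with end values $\xi,\xi_+$, by
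\[x_{iT+t}=P_{iT+t}+(1-\gamma_t)\xi+\gamma_t\xi_+,\qquad0\leq t\leq T .\]
This solves (\ref{orbit}) at the inner times. Since $\gamma_1=A_0$ and $b(1-\gamma_{T-1})=b^TA_0$, equation (\ref{orbit}) at the junction of two passages is $(E_0)$.

\subsection{The Boxes}
Fill in a passage of level $n$ completely, and count time from its start. For $0\leq t<3^nT$ the point $(x_{t+1},x_t)$ is an affine function of the end values $(\xi,\xi_+)$. This function is invertible. Indeed $\gamma_t$ is strictly increasing, and the three maps $(y_0,y_3)\mapsto(y_k,y_{k+1})$ given by (\ref{fill}) have the positive determinants $m^i$, $m^i\e^{i'}$ and $m^i\e^i\e^{i'}$. The images of the open square $(-\sigma^n,\sigma^n)^2$, for both types, are the $2T3^n$ \emph{boxes of level $n$}.

Within a passage, $F$ maps each box onto the next. It maps the last box into the first box of the other passage, because by Lemma~\ref{gn} and (\ref{eps}) the value $\xi_+$ determined by $(E_n)$ has modulus less than $\sigma^n$. For the same reason $F^{2T3^n}$ maps the closure of a box of level $n$ into that box.

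The boxes of level $0$ have disjoint closures. A box of level $n$ has three children. In its coordinates $(\xi,\xi_+)/\sigma^n$ they lie within $2\sigma$, in each coordinate, of the points
\begin{equation}\label{centres}
\begin{aligned}
&\tfrac13(0,1),\ \tfrac13(-1,0),\ \tfrac13(1,2)&&\text{for the monotone type},\\
&\tfrac13(1,-1),\ \tfrac13(0,1),\ \tfrac13(2,0)&&\text{for the exchanging type}.
\end{aligned}
\end{equation}
So the children have disjoint closures inside their parent, and at most $2\sigma$ times its diameter. As $f$ is bounded, $F$ maps the rectangle $|x|<R$, $|y|<R'$ into itself when $b<R/R'<1$ and $R$ is large. With this rectangle as the box of depth $0$, we obtain an adding machine and a boxing of it, with $q_{n+1}=2T3^n$.

\subsection{Choice of the Parameters}\label{choice}
In a passage of level $n$ and type $i$, the value at the $j$-th site of level $0$ is
\[\text{const}+U_j^n\xi+W_j^n\xi_+,\qquad0\leq j\leq3^n .\]
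The coefficients are nonnegative, and depend only on $i$ and on the numbers $m_k^0,m_k^1$ with $k<n$. We have $(U_0^n,W_0^n)=(1,0)$ and $U^n_{3^n}=0$. By positivity of the determinants above, $W_j^n>0$ for $j\geq1$ and $U_j^n/W_j^n$ decreases with $j$.

\begin{prop}\label{dodge}
The parameters can be chosen so that $A_n^i\leq C\sigma^{rn}$ for both types, and so that for every $n\geq3$ the exchanging type satisfies
\[U_j^n/W_j^n\notin[\tfrac18,8]\qquad(1\leq j\leq3^n).\]
\end{prop}
\begin{proof}
For type $i$ put $S_j^n=A_n^iU_j^n/W_j^n$. For $1\leq j\leq3^n$, (\ref{fill}) gives $U_j^{n+1}=U_j^n+m_n^i\e_n^{i'}W_j^n$ and $W_j^{n+1}=m_n^iW_j^n$. Hence $S_j^{n+1}=S_j^n+A_{n+1}^i\e_n^{i'}$. By (\ref{eps}) and monotonicity in $j$, for $n\geq k$,
\begin{equation}\label{stable}
\begin{aligned}
0\leq S_j^n-S_j^k&\leq2\Theta^{3^{k+1}}&&(1\leq j\leq3^k),\\
S_j^n&\leq2\Theta^{3^{k+1}}&&(3^k\leq j\leq3^n).
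\end{aligned}
\end{equation}

Put $m_0^0=m_0^1=1$, with either type exchanging at level $0$, and $\hat A_{-1}=\hat A_0=A_0$. For $k\geq1$ choose
\[\hat A_k\in[\Theta^{2\cdot3^k},\Theta^{3^k}]\]
so that none of the $3^k$ numbers $S_j^k$ of type $k\bmod2$ lies in $[\hat A_k/16,16\hat A_k]$. This is possible because each of them excludes an interval of logarithmic length $\log256$, while the range has logarithmic length $3^k\log(1/\Theta)$. For $k\geq0$ and $3^k\leq n<3^{k+1}$, declare the type $i=k\bmod2$ to be exchanging, and set
\[m_n^i=1,\qquad m_n^{i'}=(\hat A_{k+1}/\hat A_{k-1})^{1/(2\cdot3^k)}.\]
The definition is not circular: $\hat A_k$ depends only on the levels $n<k$, and is first used at level $3^{k-1}\geq k$. The sequence $\hat A_k$ is nonincreasing and bounded by $1$, so $m_n^{i'}\in[\Theta^3,1]$.

For $3^k\leq n\leq3^{k+1}$ we have $A_n^i=\hat A_k$, while $A_n^{i'}$ decreases from $\hat A_{k-1}$ to $\hat A_{k+1}$. For $k\geq2$ both are at most $\Theta^{3^{k-1}}\leq\Theta^{n/9}\leq\sigma^{rn}$. For $k\geq1$ we have $2\Theta^{3^{k+1}}\leq\hat A_k/16$. So (\ref{stable}) shows that no $S_j^n$ of type $i$ lies in $[\hat A_k/8,8\hat A_k]$. Divide by $A_n^i=\hat A_k$.
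\end{proof}

\section{Proof of the Main Theorems}\label{proofs}
\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $\OO$ has bounded geometry. Then (\ref{bg}) holds and Sections~\ref{boxing}--\ref{returns} apply. Fix a large $N$ and take a pattern from Corollary~\ref{patterns}, with its numbers $T_n$ and times $k_i(n)$. By Proposition~\ref{twosided} there are points $z^\pm\in\OO$, depending on $n$ and tending to $\tau$, whose $y$-coordinates $y_\pm$ satisfy
\[1/N\leq\pm\kappa y_\pm^{\ell-1}T_n\leq G/N .\]
For large $n$ the ratio $|z^+-\tau|/|z^--\tau|$ lies between $1/(2G)$ and $2G$.

Along a subsequence $\kappa y_-^{\ell-1}T_n\to-1/t$, with $t\in[N/G,N]$. The pattern has gaps at most $G$ and $p_N\geq N$, so $|p_i-t|\leq G$ for some $i\geq1$. Put $k=k_i(n)$. The numbers $y_\pm^{\ell-1}Z_k$ are bounded as $n\to\infty$. So Lemma~\ref{local}(i) and (iii), applied to the chords from $\tau$ to $z^\pm$, give
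\[z^\pm_k-\tau_k=y_\pm v_k\big(1+\kappa y_\pm^{\ell-1}Z_k+o(1)\big).\]
For $z^+$ the bracket has modulus at least $1-o(1)$. For $z^-$ it tends to $1-p_i/t$, which has modulus at most $G^2/N$. Therefore, for large $n$,
\[\frac{|z^+_k-\tau_k|}{|z^-_k-\tau_k|}\geq\frac{N}{2G^3},\qquad\text{while}\qquad\frac{|z^+-\tau|}{|z^--\tau|}\leq2G .\]
Since $G$ does not depend on $N$, this contradicts Lemma~\ref{metric}(iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{henon}]
In both cases the Cantor set is asymptotically unimodal by Section~\ref{henonlike}, hence unicritical by Proposition~\ref{asympuni}. Apply Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
Use the parameters of Proposition~\ref{dodge}. By Lemma~\ref{gn}, $f$ is $C^r$. We verify (\ref{bg1}) and (\ref{bg2}). Siblings have disjoint closures, so finitely many levels affect only the constants.

Let $B$ be the box of level $n\geq3$ at time $t$ of its passage, with $jT\leq t<(j+1)T$. The values at the sites $j$ and $j+1$ of level $0$ are affine coordinates on $B$. They are related to the Euclidean coordinates by one of finitely many invertible affine maps. So a displacement $\sigma^n(\delta,\delta_+)$ of the end values has Euclidean length
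\[\asymp\sigma^n\max_{k=j,j+1}|U_k^n\delta+W_k^n\delta_+| .\]
In particular $\diam B\asymp\sigma^nM$, where $M=\max_{k=j,j+1}(U_k^n+W_k^n)$.

Take points in two different children of $B$. By (\ref{centres}) their displacement satisfies $\frac14\leq|\delta|,|\delta_+|\leq1$. For the monotone type, $\delta$ and $\delta_+$ have the same sign. For the exchanging type, one of $U_k^n,W_k^n$ is more than eight times the other, by Proposition~\ref{dodge}. In both cases
\[|U_k^n\delta+W_k^n\delta_+|\geq\tfrac18\max(U_k^n,W_k^n).\]
So the distance between any two children is $\asymp\diam B$.

Taking $y_0=y_3$ in (\ref{fill}) shows that each child contains a segment with displacement $\delta,\delta_+\geq\Theta^3\sigma$. Its diameter is therefore at least $C^{-1}\diam B$, and we have seen that it is at most $2\sigma\diam B$. This proves (\ref{bg1}) and (\ref{bg2}).
\end{proof}

\end{document}
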